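# Determination of space-time from singularities of linear waves: non-uniqueness to all orders and rigidity of the Minkowski space

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We consider the inverse problem for the linear wave equation on a smooth Lorentzian manifold of dimension $1+n\ge 3$, when the waves are observed modulo smooth functions. Such observations contain every term of geometric optics. We show that they do not determine the conformal class of the metric, even if the unknown region is small and completely surrounded by sources and receivers. Near any metric, every bounded family of small local perturbations can be continued so that all its members produce the same singularities, to all orders, outside a prescribed open set. Thus the recent uniqueness results near the Minkowski metric depend essentially on the smooth part of the waves. On the other hand, we show that the Minkowski metric itself is determined among nearby metrics by the phases and the first two amplitudes of plane waves. Hence a weak smooth space-time cloak is impossible even modulo smooth errors.*

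## 1. Introduction and main results

We study how much of a space-time with a time-dependent metric can be recovered from the singularities of waves. Roughly speaking, an observer sends waves through an unknown region and records their complete high frequency expansions. We ask whether these records determine the region.

For non-linear waves the answer is positive. Kurylev, Lassas and Uhlmann [7, 8] showed that colliding waves create new singularities. These singularities, observed near one world line, determine the conformal class of the metric in a causal diamond. For the Einstein equations, see also [6].

We consider two questions for linear waves. The first is whether singularities determine the metric when the measurements are made everywhere around the unknown region. We show that they do not. The second is whether a curved region can produce the singularities of the empty flat space. We show that for weak fields it cannot.

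### 1.1. Notations

Let $M$ be a smooth manifold of dimension $1+n$, $n\ge2$. All metrics are $C^\infty$-smooth and have the signature $(-,+,\dots,+)$. The Minkowski metric is denoted by $g_M$, and
$$\Box_g=|g|^{-1/2}\partial_\mu|g|^{1/2}g^{\mu\nu}\partial_\nu .$$
The $C^k$-norms are defined using a fixed Riemannian metric. A family of perturbations of a metric is called *bounded* if it is bounded in every $C^k$-norm.

When $g$ is globally hyperbolic and $U\subset M$ is open, the source-to-solution map is $\Lambda_{g,U}f=u|_U$. Here $f\in\mathcal E'(U)$ and $u$ is the retarded solution of $\Box_gu=f$.

### 1.2. Inverse problem for the singularities of linear waves

**Definition 1.1.** Let $\Omega\subset M$ be open. Metrics $g_1,g_2$ are *microlocally equivalent outside* $\Omega$ if there is a compact set $K'\subset\Omega$ such that $g_1=g_2$ outside $K'$ and the following holds. If $\{i,j\}=\{1,2\}$ and $u_i\in\mathcal D'(\Omega)$ satisfies $\Box_{g_i}u_i\in C^\infty(\Omega)$, then there is $u_j\in\mathcal D'(\Omega)$ with
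$$\Box_{g_j}u_j\in C^\infty(\Omega),\qquad u_j=u_i\quad\text{in }\Omega\setminus K'.$$

Suppose that such metrics are globally hyperbolic, with the same time orientation outside $K'$, and let $U=M\setminus\overline\Omega$. Then
$$\Lambda_{g_1,U}-\Lambda_{g_2,U}:\mathcal E'(U)\to C^\infty(U).\tag{1}$$
Indeed, after the modification in $K'$, the retarded solution for $g_1$ differs from that for $g_2$ by a retarded solution with a source in $C_0^\infty(\Omega)$.

Our main result is the following.

**Theorem 1.2.** *Let $(M,\hat g)$ be a Lorentzian manifold of dimension $1+n\ge3$ and let $\Omega$ be a neighborhood of $z_0\in M$. Then $z_0$ has a compact neighborhood $K\subset\Omega$ such that for all $r\in\mathbb N$ and $\varepsilon>0$ there are $k\in\mathbb N$ and $\delta>0$ with the following property.*

*Let $\mathcal B$ be a bounded family of metrics $g$ satisfying $g=\hat g$ outside $K$ and $\|g-\hat g\|_{C^k}<\delta$. Then there are smooth metrics $g^\sharp$, $g\in\mathcal B$, such that*

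*(i) $g^\sharp=g$ outside a compact subset of $\Omega\setminus K$, and $\|g^\sharp-\hat g\|_{C^r}<\varepsilon$;*

*(ii) any two of the metrics $g^\sharp$ are microlocally equivalent outside $\Omega$.*

In other words, the same singularities are compatible with all the prescribed structures in $K$.

**Corollary 1.3.** *Let $(M,\hat g)$ be globally hyperbolic, let $\Omega\ne\emptyset$ be open, and let $r\in\mathbb N$, $\varepsilon>0$. There are globally hyperbolic metrics $g_1,g_2,\dots$, equal to $\hat g$ outside a compact subset of $\Omega$ and satisfying $\|g_i-\hat g\|_{C^r}<\varepsilon$, such that any two of them satisfy (1) and no two of them are conformally diffeomorphic.*

The smooth error in (1) cannot be removed. Oksanen, Rakesh and Salo [14, Thm. 1.1] proved that the exact Cauchy data of $\Box_g$ on the boundary of a ball determine $g$ up to a diffeomorphism, among metrics that are $C^2$-close to $g_M$ and equal to it outside the ball. Thus, for $\hat g=g_M$ and a ball $\Omega$, the metrics of Corollary 1.3 are distinguished by linear waves, but only by their smooth parts.

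**Example 1.** Let $\hat g$ be a Friedmann universe filled with dust. Then $\mathrm{Ein}(\hat g)(v,w)>0$ for all future pointing causal vectors $v,w$. This condition is stable under compactly supported $C^2$-small perturbations. Hence Corollary 1.3 gives different stress-energy tensors, all satisfying the dominant energy condition, whose gravitational fields have the same effect on the singularities of scalar waves. No equation of state is claimed for this matter.

### 1.3. Cloaking in the Minkowski space

A space-time cloak [4, 10] is a structure that hides a region so that the observations are those of the empty space. Perfect smooth cloaking is excluded for non-linear waves by [7], and for linear waves by [13].

Theorem 1.2 might suggest that cloaking is possible modulo smooth errors. However, the construction modifies every member of $\mathcal B$, including $\hat g$ if it belongs to $\mathcal B$. Our second theorem shows that this is necessary.

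**Theorem 1.4.** *Let $\Omega\subset\mathbb R^{1+n}$, $n\ge2$, be an open ball. There are $k\in\mathbb N$ and $\delta>0$ such that if $\|g-g_M\|_{C^k}<\delta$ and $g$ is microlocally equivalent to $g_M$ outside $\Omega$, then $g=\Phi^*g_M$ for a diffeomorphism $\Phi$ that is the identity outside $\Omega$.*

The proof uses only the phases and the first two amplitudes of plane waves. We do not know whether the smallness assumption can be dropped.

### 1.4. Earlier results

Singularities are a standard source of information in hyperbolic inverse problems. For time-independent metrics they give the travel times, and then the metric under geometric assumptions [19, 20]. For Lorentzian metrics they give the scattering relation of light rays and the light ray transforms of the lower order terms [15, 21]. Stefanov formulated the resulting rigidity problem and obtained positive results for stationary and real-analytic metrics [17, 18]. Equality of the scattering relations is only the first of the infinitely many conditions contained in Definition 1.1.

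The light ray transform does not detect time-like singularities [9], and it is therefore severely unstable [3]. Instability alone does not give non-uniqueness: in the Minkowski space the transform is injective on compactly supported functions. The counterexamples of Oksanen and Sarkkinen [16] concern exact data on non-compact domains. In Theorem 1.2 the unknown region is compact and the geometry can be arbitrarily close to flat.

### 1.5. How the metrics are constructed

In a thin layer to the future of $K$, we modulate the wave speed rapidly, with a time-like wave covector. The linear effect of such a modulation on singularities is negligible. Its quadratic effect is a dispersive correction to the Hamiltonian. Using covectors close to the light cone, we control how this correction depends on the direction. Using several frequencies, we separate the orders of geometric optics. An iteration then removes the difference of the scattering operators up to any fixed order, and a second iteration removes all orders.

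The averaging of fast oscillations is classical [2]. Correcting errors by the quadratic effect of oscillations, and combining corrections with smoothing, are ideas of Nash [11, 12]. The proof of Theorem 1.4 uses the eikonal coordinates of [13, 14] and an identity analogous to the trace formulas in [22].

## 2. Reduction to a control problem for symbols

### 2.1. The local model

We use Gaussian coordinates near $z_0$, so that $\hat g=-dt^2+\gamma(t,x)$. We extend $\gamma$ from a small neighborhood $\Omega_0\subset\Omega$ of $z_0$ to $\mathbb R^{1+n}$ so that it is Euclidean outside a compact set. Let $c_0$ be larger than the coordinate speed of light.

Choose $R,T>0$ with $c_0T<R/2$, and the origin of the coordinates, so that $z_0=(T/3,0)$ and $[0,T]\times\overline B(5R)\subset\Omega_0$. We set
$$K=[T/4,T/2]\times\overline B(R),\qquad K_1=[T/4,3T/4]\times\overline B(3R).$$

In Sections 2–4 all metrics are equal to $\hat g$ outside $K_1$. They are so close to $\hat g$ that $dt$ is time-like and the speed of light is less than $c_0$. For $t\ge 2T/3$ they have the form
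$$g_\sigma=(1+\sigma)^{n/(n-1)}\big(-dt^2+(1+\sigma)^{-1}\gamma\big),\tag{2}$$
where $\sigma(t,x)$ is a small function.

### 2.2. The Hamiltonian of the positive frequency waves

A *symbol of order* $k$ is a formal series $u=\sum_{i\ge0}\hbar^iu_i(y)$, where $y=(x,\xi)$, $\xi\neq0$, and $u_i$ is smooth and homogeneous of degree $k-i$ in $\xi$. We use the Weyl product $\#$ and the bracket
$$\{u,v\}=\tfrac i\hbar(u\#v-v\#u)=\partial_\xi u\cdot\partial_xv-\partial_xu\cdot\partial_\xi v+O(\hbar^2).$$
The bracket is real and even in $\hbar$. Its $\hbar^{2j}$-term contains $2j+1$ derivatives of each factor. Setting $\hbar=1$ and summing asymptotically, we identify symbols with pseudodifferential operators modulo smoothing operators.

Write $|g|^{1/2}g^{-1}=\rho\,(-(\partial_t+\mathsf v)^{\otimes2}+\gamma_g^{-1})$, where $\mathsf v$ and $\gamma_g^{-1}$ are spatial. Then
$$-\hbar^2\rho^{-1/2}|g|^{1/2}\,\Box_g\,\rho^{-1/2}=-\mathsf D^2+Q,\qquad \mathsf D=\hbar D_t+\mathsf v\cdot\xi,$$
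where $Q=\gamma_g^{-1}(\xi,\xi)+\hbar^2q(t,x)$ and $q$ is real. Indeed, both sides are real symmetric operators with the same principal symbol.

For the metric (2) we have $\mathsf v=0$, $\rho=(\det\gamma)^{1/2}$ and
$$Q=\hat Q+\xi_i\#(\sigma\gamma^{ij})\#\xi_j+\hbar^2\rho^{-1/2}\partial_i(\sigma\gamma^{ij}\partial_j\rho^{1/2}).\tag{3}$$
Here and below, a hat over a symbol or an evolution operator refers to $\hat g$.

Denote $u'=\partial_tu+\{\mathsf v\cdot\xi,u\}$. We define symbols $\mathsf B$, $\mathsf C$ with positive leading terms, and a symbol $H$, by
$$\mathsf B\#\mathsf B+i\hbar\mathsf B'=Q,\qquad \mathsf C\#\mathsf C=\mathsf B+\overline{\mathsf B},\qquad H=\mathsf v\cdot\xi+(\mathsf C\#\mathsf B+i\hbar\mathsf C')\#\mathsf C^{-1}.\tag{4}$$
These equations are solved recursively. Each coefficient depends locally on finitely many derivatives of $g$. They give
$$\mathsf D^2-Q=(\mathsf D-\mathsf B)\,\mathsf C^{-1}(\hbar D_t+H)\,\mathsf C.\tag{5}$$

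**Lemma 2.1.** *The symbol $H$ is real and even in $\hbar$.*

**Proof.** The symbol $\mathsf C$ is real, and
$$\mathsf C\#(H-\overline H)\#\mathsf C=(\mathsf B\#\mathsf B+i\hbar\mathsf B')-(\overline{\mathsf B}\#\overline{\mathsf B}-i\hbar\overline{\mathsf B}{}')=Q-\overline Q=0.$$
Thus $H$ is real. All operations in (4) preserve the class of series in $i\hbar$ with real coefficients. This class contains $Q$, and hence $H$. A real series in this class is even. $\square$

We will consider the evolution equation
$$\partial_tu+\{H,u\}=0.\tag{6}$$
It is a triangular system of transport equations along light rays. By Duhamel's formula and the inequality $2j+1\le3j$ for $j\ge1$, its solution operator between two times has the form
$$Su=\sum_{j\ge0}\hbar^{2j}\sum_{|\alpha|\le3j}c_{j\alpha}\,(\partial^\alpha u)\circ\kappa,\tag{7}$$
where $\kappa$ is the backward Hamilton flow of the leading term of $H$.

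We call $Y=(X_1,\dots,X_n,\Xi_1,\dots,\Xi_n)$ a *canonical tuple* if the $X_k$ and $\Xi_k$ are real even symbols of orders $0$ and $1$, respectively, and $\{Y_k,Y_l\}=\{y_k,y_l\}$. By Lemma 2.1 and the Jacobi identity, (6) preserves canonical tuples. Let $Y_g(t)$ be the solution with $Y_g(0)=y$.

**Lemma 2.2.** *If $Y_{g_1}(T)=Y_{g_2}(T)$, then $g_1$ and $g_2$ are microlocally equivalent outside $\Omega$.*

**Proof.** Let $U_i(t)$ be the unitary propagator of $D_t+H_i$. By (6), the operator $U_i(t)^{-1}Y_{g_i}(t)U_i(t)$ is constant modulo smoothing operators. Hence $E=U_2(T)^{-1}U_1(T)$ commutes with every $D_{x_k}$ modulo smoothing operators. Thus its kernel has the property that $E(x+z,x'+z)-E(x,x')$ is smooth for every $z$.

Rays starting from distant points do not meet $K_1$. Therefore $E(x,x')-\delta(x-x')$ is smooth for large $|x'|$, and by translation it is smooth everywhere.

By (5), both $\mathsf C_i^{-1}U_i(t)w$ and its complex conjugate solve $(\mathsf D^2-Q)u\in C^\infty$. As $\mathsf B_i$ is elliptic with a positive principal symbol, sums of these two types of solutions realize all compactly supported Cauchy data modulo $C^\infty$. Moreover, $\rho_i,\mathsf B_i,\mathsf C_i$ do not depend on $i$ at $t=0$ and $t=T$. We conclude that if $\Box_{g_i}\tilde u_i=0$, with the same compactly supported Cauchy data at $t=0$, then $\tilde u_2-\tilde u_1$ is smooth for $t>3T/4$.

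Now let $\Box_{g_1}u_1\in C^\infty(\Omega)$. We define $\tilde u_i$ using the Cauchy data of $u_1$ at $t=0$, multiplied by a function in $C_0^\infty(B(5R))$ that equals one in $B(4R)$. Then $u_1-\tilde u_1$ is smooth near $K_1$, and $\tilde u_2-\tilde u_1$ is supported in $J^+(K_1)$.

Let $\zeta(t)$ be smooth, equal to one for $t\le4T/5$ and zero for $t\ge T$. Then
$$u_2=u_1+\zeta\,(\tilde u_2-\tilde u_1)$$
has the required properties, with $K'=[0,T]\times\overline B(4R)$. The roles of $g_1$ and $g_2$ can be interchanged. $\square$

Below, $\|\cdot\|_r$ is the $C^r$-norm in $y$. At time $t$ it is taken over the set $|x|\le5R-c_0t$, $\frac12\le|\xi|\le2$. The range of $x$ is preserved by backward rays, and by homogeneity any other compact range of $|\xi|$ gives an equivalent norm. We use the standard inequalities [5, App. A]
$$\|u\|_k\le C\|u\|_0^{1-k/r}\|u\|_r^{k/r},\qquad \|uv\|_r\le C(\|u\|_r\|v\|_0+\|u\|_0\|v\|_r),$$
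$$\|u\circ\kappa\|_r\le C(\|u\|_r+\|u\|_1\|\kappa\|_r)\quad\text{when }\|\kappa\|_1\le C.\tag{8}$$

## 3. Analysis of waves in rapidly modulated metrics

In this section we fix $J\ge5$ and consider symbols modulo $\hbar^{2J+1}$. We use a large parameter $N$ and a time $t_0\in[2T/3,3T/4)$. Constants may depend on $J$ and $\hat g$, but not on $N$ or $t_0$. Lengths and angles of covectors are measured with $\gamma(t_0,x)$.

### 3.1. The kernels

Let $\theta\in S^{n-1}$ be a constant covector and let $1+N^{-2}\le s\le2$. Let $\mu=\mu_\theta(x,\xi)$ be the cosine of the angle between $\theta$ and $\xi$. We denote $d=s-\mu$ and $\beta=(s^2-1)/2$, and define
$$P_j(s,\mu)=\beta^{2j-1}\left(\frac{(\beta-\mu d)^2}{d^{2j+2}}-\delta_{j0}\,\mu^2\right),\qquad j\ge0.\tag{9}$$

Since $2(1-\mu)$ is the squared distance between two unit covectors, the first derivatives of $d$ in $(x,\xi,\theta)$ are $O((1-\mu)^{1/2})=O(Nd)$. The higher ones are $O(1)=O(N^2d)$. Hence
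$$|\partial^\alpha_{x,\xi,\theta}\,d^{-1}|\le C_\alpha N^{2+|\alpha|}.\tag{10}$$

The next lemma shows that each family $P_j$ approximates arbitrary functions at a polynomial cost.

**Lemma 3.1.** *There is $p=p(n,J)$ such that for all large $N$ there are at most $N^p$ pairs $(\theta_i,s_i)$, and linear operators $T_0,\dots,T_J$ on compactly supported functions on $\{|\xi|=1\}$, with the following properties.*

*(i) We have $\|T_j\psi\|_0\le C\|\psi\|_0$ and $\|(1-T_j)\psi\|_r\le C_rN^{-1}\|\psi\|_{r+1}$.*

*(ii) We can write $T_j\psi=\sum_iw_i(x)P_j(s_i,\mu_{\theta_i})+e$, where*
$$\|w_i\|_r\le C_rN^{p+r}\|\psi\|_0,\qquad \|e\|_r\le C_rN^{r-11}\|\psi\|_0 .$$

*The $x$-supports of $T_j\psi$ and $w_i$ lie within the distance $1/N$ of that of $\psi$.*

**Proof.** As $2(\beta-\mu d)=d^2-(1-\mu^2)$, we have
$$4\beta^{1-2j}P_j=d^{2-2j}-2(1-\mu^2)d^{-2j}+(1-\mu^2)^2d^{-2j-2}-4\delta_{j0}\mu^2 .$$
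Let $q=2j+n$. Using $1-\mu^2\le2d$, we obtain at $s=1+N^{-2}$
$$k_j(\mu):=(-\partial_s)^n(\beta^{1-2j}P_j)=c\,(1-\mu^2)^2d^{-q-2}+O(d^{1-q}),\qquad c>0.$$

When $\mu=\cos\alpha$, the number $d$ is comparable to $N^{-2}+\alpha^2$. Since $2q>n$,
$$\int_{S^{n-1}}d^{-q}\le CN^{2q-n+1},\qquad \int_{S^{n-1}}(\alpha\, d^{-q}+d^{1-q})\le CN^{2q-n}.$$
The first term of $k_j$ is non-negative and $O(d^{-q})$, and it is comparable to $d^{-q}$ when $1\le N\alpha\le2$. Hence $\int k_j$ is comparable to $N^{2q-n+1}$. We normalize $k_j$ to have integral one. Then $\int|k_j|\le C$ and $\int\alpha|k_j|\le C/N$.

Using a smooth orthonormal frame, we identify $\{|\xi|=1\}$ with $\mathbb R^n\times S^{n-1}$. Let $T_j$ be a rotation invariant mollification at the scale $1/N$ in both variables, followed by the spherical convolution with $k_j$. It commutes with translations and rotations, so the above moment bounds give (i).

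After a change of variables on the sphere,
$$T_j\psi=\int_{S^{n-1}} k_j(\mu_\theta)\,\tilde\psi(x,\theta)\,d\theta,\qquad \|\tilde\psi\|_r\le C_rN^r\|\psi\|_0 .$$
We replace $\partial_s^n$ by a forward difference quotient with the step $N^{-p_1}$, and then the integral by a Riemann sum with the mesh $N^{-p_2}$. By (10), the $C^r$-norms of the errors are at most
$$C_rN^{r+p_0}\big(N^{-p_1}+N^{np_1-p_2}\big)\|\psi\|_0,$$
where $p_0$ depends only on $n$ and $J$. We choose first $p_1$ and then $p_2$ large. As $\beta\ge N^{-2}$, the weights are polynomially bounded. This proves (ii). $\square$

### 3.2. The modulations and the symbol classes

We set
$$L=2p+6J+20,\qquad \ell=N^{-L},\qquad \lambda=N^{3L},\qquad h=\lambda^{-1}N^{-3}.\tag{11}$$
We divide $[t_0,t_0+\ell]$ into *slots* of equal length $\tau$, one for each triple $(\theta_i,s_i,k)$ with $k=1,\dots,J+1$. Then $N\le\tau^{-1}\le\lambda\ell$. In the slot $(\theta,s,k)$ we take
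$$\sigma=A(t,x)\cos k\vartheta,\qquad \vartheta=\lambda\big(s|\theta|(t-t_0)-\theta\cdot x\big),\tag{12}$$
where $A$ vanishes near the ends of the slot and for $|x|\ge3R$.

A *profile* is a symbol $u(t,y,\vartheta)$ that is $2\pi$-periodic in $\vartheta$ and independent of $\vartheta$ near the ends of the slots. It represents the symbol obtained by substituting $\vartheta$ from (12). Derivatives, products and brackets of profiles are computed accordingly, by the chain rule. The mean of $u$ in $\vartheta$ is denoted by $\langle u\rangle$. A profile is *slow* if it does not depend on $\vartheta$.

For a family of profiles we write $u\in\Sigma(\delta)$ if the partial derivatives of its coefficients satisfy
$$h^i\,|\partial_t^k\partial_y^\alpha\partial_\vartheta^lu_i|\le C_{k\alpha l}\,\delta\,\tau^{-k}N^{|\alpha|},\qquad 0\le i\le2J.$$
An operator has *size* $q$ if it maps $\Sigma(\delta)$ to $\Sigma(q\delta)$.

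The total derivatives $\partial_t,\partial_x$ have size $\lambda$, and $\partial_\xi$ has size $N$. Since $h\lambda N\le1$,
$$\Sigma(\delta)\#\Sigma(\delta')\subset\Sigma(\delta\delta'),\qquad \{\Sigma(\delta),\Sigma(\delta')\}\subset\Sigma(\lambda N\delta\delta').\tag{13}$$
For slow profiles the bracket is in $\Sigma(N^2\delta\delta')$, and it differs from the Poisson bracket by an element of $\Sigma(h^2N^6\delta\delta')$. By (6) and (7), the background evolution $\hat S$ within our interval has size $1$ on slow profiles, and $\hat S-1$ has size $\ell N^2$.

We also use the *frozen calculus*, indicated by $\circ$. In it, $(t,x)$ are parameters, and we make the replacements
$$\partial_x\to-\lambda\theta\,\partial_\vartheta,\qquad \partial_t\to\lambda s|\theta|\,\partial_\vartheta,\qquad Q\to\gamma^{ij}(t_0,x)\,\xi_i\#(1+\sigma)\#\xi_j .$$
This is the exact calculus of a constant metric modulated with a constant amplitude and a linear phase. The total and the frozen derivatives differ by operators of size $\lambda\ell$. Thus freezing changes the products in (13) by $\ell$ times the stated bounds.

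Assume from now on that
$$A\in\Sigma(a),\qquad a\le\lambda^{-2}.\tag{14}$$
The recursion (4) consists of finitely many square roots, divisions by positive leading terms, products, and operations $\hbar\partial_t$ and $\hbar\,\partial_x\otimes\partial_\xi$ of size at most one. Hence (3) and Taylor's formula in $\sigma$ give
$$H=\hat H+V_1+V_2+V_3,\qquad V_i\in\Sigma(a^i),$$
where $V_1$ is linear and $V_2$ is quadratic in $\sigma$. Moreover,
$$\langle V_1\rangle=0,\qquad \hat H-|\xi|\in\Sigma(\ell),\qquad V_i-V_i^\circ\in\Sigma(\ell a^i),\quad i=1,2.$$
We denote $\mathcal D=\partial_t+\{\hat H,\cdot\}$.

**Lemma 3.2.** *Let $G\in\Sigma(\delta)$ and $\langle G\rangle=0$. For every $q$ there is $W\in\Sigma(\delta N^2/\lambda)$ with $\langle W\rangle=0$ such that*
$$\mathcal DW-G\in\Sigma(\delta N^{-q}),\qquad W-(\mathcal D^\circ)^{-1}G\in\Sigma(\delta\ell N^5/\lambda).$$

**Proof.** The operator $\mathcal D^\circ$ is the sum of $\lambda|\theta|(s-\mu)\partial_\vartheta$ and an operator that is divisible by $\hbar^2$ and has size $\lambda(h\lambda)^2=\lambda N^{-6}$. By (10) and a finite Neumann series, $\mathcal D^\circ$ has an inverse of size $N^2/\lambda$ on profiles with mean zero.

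The operator $\mathcal D-\mathcal D^\circ$ preserves these profiles and has size $\lambda N\ell$. Thus $(\mathcal D^\circ)^{-1}(\mathcal D-\mathcal D^\circ)$ has size $\ell N^3\le N^{-1}$. A partial sum of the corresponding Neumann series gives $W$. $\square$

### 3.3. The fast scale disappears after the modulation

Let $S$ be the solution operator of (6) from $t_0$ to $t_0+\ell$. For even symbols $u=\sum_{j\le J}\hbar^{2j}u_{2j}$ we denote
$$[u]_r=\sum_{j=0}^J\|u_{2j}\|_{r+3(J-j)} .$$
The essential point in the next lemma is that a derivative costs $N$, although the metric oscillates with the frequency $\lambda$.

**Lemma 3.3.** *(i) Let $\partial_tu+\{H,u\}=G$, where $G\in\Sigma(\delta)$ and $u(t_0)\in\Sigma(\delta)$. Then $u(t_0+\ell)\in\Sigma(\delta)$.*

*(ii) There is $b=b(n,J)$ such that for all $r\ge1$ and all even symbols of order $0$ or $1$,*
$$[Su]_r\le C_rN^b\big([u]_r+N^{r-1}[u]_1\big).$$

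*The constants depend on $A$ only through the constants in (14).*

**Proof.** (i) We solve $\mathcal DU=G$, $U(t_0)=u(t_0)$ modulo $\Sigma(\delta/N)$, using $\hat S$ for $\langle G\rangle$ and Lemma 3.2 for $G-\langle G\rangle$. Then $U\in\Sigma(\delta)$. As $\lambda Na\le1/N$, the difference $u-U$ solves the original equation with zero initial value and a source in $\Sigma(\delta/N)$. After $q$ such steps the source is in $\Sigma(\delta N^{-q})$.

By (14), the Hamilton field of the leading term of $H$ is bounded in $C^1$. Gronwall's inequality then bounds each derivative of $\kappa$ and $c_{j\alpha}$ in (7) by a power of $N$. Hence the $C^r$-norm of the remaining solution is $O(\delta N^{C(r)-q})$, which is $O(\delta)$ for large $q$. All the constructed profiles are slow at $t_0+\ell$. This proves (i).

(ii) By (i), we have $S(y^\alpha)\in\Sigma(1)$ for every monomial. The map $\kappa$ is the leading term of $Sy$. Moreover, $c_{j\alpha}(y)$ is the $\hbar^{2j}$-coefficient of $S((\cdot-z)^\alpha/\alpha!)(y)$ at $z=\kappa(y)$. Hence
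$$\|\kappa\|_r\le C_rN^r,\qquad \|c_{j\alpha}\|_r\le C_rh^{-2J}N^r .$$
As $\|\kappa\|_1\le C$, the claim follows from (7) and (8). $\square$

### 3.4. The second order interaction term

In the slot $(\theta,s,k)$, let
$$H_{\rm eff}=-\frac{A^2}{8}\sum_{j=0}^J(k\hbar\lambda|\theta|)^{2j}\,|\xi|^{1-2j}P_j(s,\mu_\theta).\tag{15}$$

**Proposition 3.4.** *For a slow symbol $u\in\Sigma(1)$ and every $q$,*
$$Su-\hat Su+\Big\{\int_{t_0}^{t_0+\ell}H_{\rm eff}\,dt,\ u\Big\}\in\Sigma\big(\ell^2a^2N^8+(\lambda Na)^3+N^{-q}\big).$$

**Proof.** Using Lemma 3.2 we solve, up to errors of arbitrarily high order,
$$\mathcal DW_1=V_1,\qquad \mathcal DW_2=G-\langle G\rangle,\qquad\text{where } G=V_2+\tfrac12\{W_1,V_1\}\in\Sigma(a^2N^3).$$
Let $\hat u(t)$ be the background evolution of $u$. Let $w$ be the slow solution of
$$\mathcal Dw=-\{\langle G\rangle,\hat u\},\qquad w(t_0)=u,$$
and set
$$U=w-\{W_1+W_2,w\}+\tfrac12\{W_1,\{W_1,w\}\}.$$

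In $\partial_tU+\{H,U\}$ the terms linear in $A$ cancel. By the Jacobi identity, the quadratic terms add up to
$$\{V_2+\tfrac12\{W_1,V_1\}-G,\hat u\}=0.$$
The remaining terms are in $\Sigma((\lambda Na)^3+N^{-q})$ by (13). Since $U=w$ at both ends of the interval, Lemma 3.3 (i) gives the same bound for $Su-w(t_0+\ell)$.

By Lemma 3.2, we have $\langle G\rangle-\langle G^\circ\rangle\in\Sigma(\ell a^2N^6)$. In Duhamel's integral for $w-\hat u$ we replace $\langle G\rangle$ by $\langle G^\circ\rangle$, and the background evolution by the identity. The resulting error is in $\Sigma(\ell^2a^2N^8)$. It remains to show that $\langle G^\circ\rangle=H_{\rm eff}$.

This is an algebraic identity in the frozen calculus. We compute modulo $A^3$ with Laurent series in $\hbar$, without truncating them. The profiles are then trigonometric polynomials. They act on formal plane waves by the Weyl rule: $F(\xi)e^{i\eta\cdot x/\hbar}$ maps $e^{i\xi\cdot x/\hbar}$ to $F(\xi+\eta/2)e^{i(\xi+\eta)\cdot x/\hbar}$.

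For $W=W_1^\circ+W_2^\circ$, expanding the conjugation to the second order gives
$$e^{iW/\hbar}(\hbar D_t+H^\circ)e^{-iW/\hbar}=\hbar D_t+E,\qquad E=|\xi|+\langle G^\circ\rangle .$$
By (5), the equation $\partial_t^2v-\nabla\cdot((1+A\cos k\vartheta)\nabla v)=0$ therefore has the formal solution
$$v=(\mathsf C^\circ)^{-1}e^{-iW/\hbar}e^{i(\xi\cdot x-Et)/\hbar}=e^{i(\xi\cdot x-Et)/\hbar}\sum_lv_le^{ilk\vartheta}.$$
Here $v_0$ is invertible and $v_l=O(A)$ for $l\ne0$.

Let $|\xi|=1$ and $\epsilon=k\hbar\lambda|\theta|$. The harmonics $l=\pm1$ at order $A$, and $l=0$ at order $A^2$, give
$$\pm2\epsilon(d\mp\epsilon\beta)v_{\pm1}+\tfrac A2(1\mp\epsilon\mu)v_0=0,\qquad (1-E^2)v_0+\tfrac A2\sum_\pm(1\mp\epsilon\mu)v_{\pm1}=0.$$
Hence
$$E-1=-\frac{A^2}{16\epsilon}\left(\frac{(1-\epsilon\mu)^2}{d-\epsilon\beta}-\frac{(1+\epsilon\mu)^2}{d+\epsilon\beta}\right)=-\frac{A^2}8\sum_{j\ge0}\epsilon^{2j}P_j(s,\mu).$$
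By homogeneity this is (15). $\square$

Note that $P_j\ge0$ for $j\ge1$, so all dispersive terms in (15) have the same sign. To obtain both signs we will compare two modulated metrics.

## 4. Construction of the equivalent metrics

### 4.1. The difference of two canonical tuples

Let $1\le\nu\le N$. For symbols depending only on $y$, we define $\Sigma_\nu(\delta)$ as $\Sigma(\delta)$, but with $\nu^{|\alpha|}$ in place of $N^{|\alpha|}$. We also use the weighted norm
$$\|u\|_{0,N}=\sum_{j=0}^Jh^{2j}\|u_{2j}\|_0,$$
which decreases as $N$ grows.

**Lemma 4.1.** *Let $Y,Y^*$ be canonical tuples with $Y^*\in\Sigma_\nu(N)$ and $Y-Y^*\in\Sigma_\nu(\epsilon)$, where $\epsilon\le h^2$. There is a real even symbol $f\in\Sigma_\nu(\epsilon N^2)$ of order one, supported in the support of $Y-Y^*$, such that*
$$Y-Y^*-\{f,Y^*\}\in\Sigma(\epsilon h^2N^{17}).$$

**Proof.** Let $\Pi$ be the constant Poisson tensor. The Jacobian matrix $DY^*\in\Sigma_\nu(N^2)$ satisfies
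$$DY^*\,\Pi\,(DY^*)^t=\Pi+E,\qquad E\in\Sigma_\nu(h^2N^8).$$
Thus $(DY^*)^{-1}\in\Sigma_\nu(N^2)$, and we can write $Y-Y^*=ZY^*$ with a vector field $Z\in\Sigma_\nu(\epsilon N^2)$.

We subtract the commutation relations of the two tuples and replace the brackets by the Poisson brackets $\{\cdot,\cdot\}_0$. This gives
$$\{ZY_k^*,Y_l^*\}_0+\{Y_k^*,ZY_l^*\}_0\in\Sigma(\epsilon h^2N^7).$$
The left hand side equals $ZE_{kl}-(\mathcal L_Z\Pi)(dY_k^*,dY_l^*)$. Hence $\mathcal L_Z\Pi\in\Sigma(\epsilon h^2N^{15})$. Equivalently, the form $\alpha=Z^x\cdot d\xi-Z^\xi\cdot dx$ satisfies $d\alpha\in\Sigma(\epsilon h^2N^{15})$.

The coefficient $\alpha_{2j}$ is homogeneous of degree $1-2j\ne0$. Let
$$f_{2j}=(1-2j)^{-1}\,\xi\cdot Z^x_{2j}.$$
Cartan's formula for the field $\xi\cdot\partial_\xi$ gives $\alpha-df\in\Sigma(\epsilon h^2N^{15})$. Thus $Z$ is the Hamilton field of $f$ up to this error, and the claim follows. $\square$

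### 4.2. Removing the difference up to a fixed order

We fix $\chi\in C_0^\infty(B(3R))$ with $\chi=1$ in $B(2R)$.

**Proposition 4.2.** *Let $J\ge5$, $\varepsilon>0$, $[t_0,t_0+\varepsilon]\subset[2T/3,3T/4]$ and $R_0+(1+c_0)\varepsilon\le2R$. Let $\mathcal Y$ be a family of canonical tuples that coincide for $|x|\ge R_0$ and satisfy $[Y]_r\le\Gamma_r$ for all $r$. Let $Y^*\in\mathcal Y$.*

*There are $r_0=r_0(n,J)$ and $N_*$, depending only on $J,\varepsilon,\hat g,\Gamma_0,\dots,\Gamma_{r_0}$, with the following property. Assume that for some $N_0\ge N_*$*
$$\|Y-Y^*\|_{0,N_0}\le N_0^{-6JL},\qquad Y\in\mathcal Y.\tag{16}$$
*Then there is a bounded family of smooth functions $\sigma_Y$, supported in $[t_0,t_0+\varepsilon]\times\operatorname{supp}\chi$ and satisfying $\|\sigma_Y\|_{C^{J-1}}<\varepsilon$, such that the following holds. If each $Y$ is evolved from $t_0$ to $t_0+\varepsilon$ in the metric $g_{\sigma_Y}$, the resulting tuples coincide modulo $\hbar^{2J+1}$. For $|x|\ge R_0+(1+c_0)\varepsilon$ they coincide to all orders.*

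**Proof.** *Step 1: The parameters.* Let $m_0=6JL$. Below we choose thresholds $N_*(m)\ge2^m$, and we take $N_*\ge N_*(m_0)$. We define
$$N_{i+1}=N_i^{1+1/m_i},\qquad t_{i+1}=t_i+N_i^{-L}.$$
We set $m_{i+1}=m_i+1$ if $N_{i+1}\ge N_*(m_i+1)$, and $m_{i+1}=m_i$ otherwise. Then $N_i\ge N_*(m_i)$, $N_{i+1}\ge2N_i$, and $m_i\to\infty$.

On $[t_i,t_{i+1}]$ we use a modulation (12) with $N=N_i$. It will satisfy (14) with constants independent of $i$, $m_i$ and $\mathcal Y$. Let $Y_i$ be the tuple at the time $t_i$. We show by induction that
$$\|Y_i-Y_i^*\|_{0,N_i}\le N_i^{-m_i},\qquad \|Y_i^*\|_{0,N_i}\le\Gamma_0+\sum_{l<i}N_l^{-1},\tag{17}$$
and that the tuples coincide to all orders for $|x|\ge R_0+c_0(t_i-t_0)+\sum_{l<i}N_l^{-1/2}$. We take $N_*$ so large that $\sum_l N_l^{-1/2}<\varepsilon$.

Assume that these claims hold for $i$, and denote $N=N_i$, $m=m_i$.

*Step 2: High derivatives.* We apply Lemma 3.3 (ii) to the quantities $[Y_l]_r+N_{i-1}^{r-1}[Y_l]_1$, $l\le i$. Since $C_r^i\le C_r'\prod_{l<i}N_l$, we obtain
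$$[Y_i]_r\le C_r\Gamma_rN_{i-1}^{r}\prod_{l<i}N_l^{b+1},$$
where $N_{-1}=1$. For $l<i$ we have $\log N_l\le\frac m{m+1}\log N_{l+1}$. Hence $\prod_{l<i}N_l\le N^m$, and
$$[Y_i]_r\le C_r\Gamma_r\,\nu^r,\qquad \nu=N^{1-1/(2m+2)},\qquad\text{for }r\ge2(b+1)m(m+1).$$
Interpolating between this and (17), with $r$ large, we get
$$Y_i^*\in\Sigma_\nu(N),\qquad Y_i-Y_i^*\in\Sigma_\nu(N^{1-m}).$$
Here each constant depends on $m$ and on finitely many $\Gamma_r$, but not on $i$.

Lemma 4.1 now gives $f\in\Sigma_\nu(N^{3-m})$ with
$$Y_i-Y_i^*-\{f,Y_i^*\}\in\Sigma(N^{-m-4}).\tag{18}$$
For $Y=Y^*$ we have $f=0$.

*Step 3: The amplitudes.* Let $m'=20(m+1)$. On $|\xi|=1$ we set
$$\psi_j=\sum_{l=0}^{m'-1}(1-T_j)^lf_{2j},\qquad\text{so that}\qquad f_{2j}-T_j\psi_j=(1-T_j)^{m'}f_{2j}.$$
Since $(\nu/N)^{m'}=N^{-10}$, Lemma 3.1 (i) gives
$$h^{2j}\|f_{2j}-T_j\psi_j\|_r\le CN^{r-m-7}.$$
When $N_*(m)$ is large enough, we have
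$$h^{2j}\|\psi_j\|_0\le N^{4-m},\qquad m'/N\le N^{-1/2}.\tag{19}$$

Let $w_{lj}$ be the weight of $T_j\psi_j$ at the node $(\theta_l,s_l)$ in Lemma 3.1 (ii). We define $z_{lk}(x)$ by the Vandermonde system
$$\sum_{k=1}^{J+1}k^{2j}z_{lk}=-(\lambda|\theta_l|)^{-2j}w_{lj},\qquad j=0,\dots,J.$$
Let $w_*=N^{p+6J+5-m}$. As $h\lambda=N^{-3}$, it follows from (19) that $z_{lk}\in\Sigma(w_*/N)$, with constants independent of $m$ and $\mathcal Y$.

Fix a real $\eta\in C_0^\infty(0,1)$ with $\int\eta^2=8$. In the slot $(\theta_l,s_l,k)$, starting at the time $t_{lk}$, we take
$$A=\tau^{-1/2}\,\eta\big((t-t_{lk})/\tau\big)\,\chi(x)\,\big(w_*+z_{lk}(x)\big)^{1/2}.$$
Then (14) holds with uniform constants and $a=(w_*/\tau)^{1/2}$. By (11),
$$\ell a^2\le(J+1)N^{L-15-m},\qquad a\le N^{L-m/2}.\tag{20}$$

The amplitudes for $Y$ and $Y^*$ coincide outside the $N^{-1/2}$-neighborhood of the support of $f$. Together with the finite speed of propagation for (6), this gives the claim on the supports for $i+1$.

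Let $F$ be the difference of the integrals $\int H_{\rm eff}\,dt$ for $Y$ and for $Y^*$. The terms containing $w_*$ cancel. By (15),
$$F_{2j}=\sum_lw_{lj}P_j(s_l,\mu_{\theta_l})\qquad\text{on }|\xi|=1.$$
Therefore
$$F-f\in\Sigma(N^{-m-7}).\tag{21}$$

*Step 4: The new difference.* Let $S$ and $S_*$ be the solution operators on $[t_i,t_{i+1}]$ for $Y$ and $Y^*$. Then
$$Y_{i+1}-Y_{i+1}^*=S(Y_i-Y_i^*)+(S-S_*)Y_i^*.$$
As $m\ge30L$, the bounds (20) give
$$N\big(\ell^2a^2N^8+(\lambda Na)^3\big)\le CN^{-m-4}.$$
Thus Proposition 3.4 shows that, modulo $\Sigma(N^{-m-4})$, the two terms on the right are $Y_i-Y_i^*$ and $-\{F,Y_i^*\}$. By (18) and (21),
$$Y_{i+1}-Y_{i+1}^*\in\Sigma(N^{-m-4}).$$
Proposition 3.4 also gives $Y_{i+1}^*-Y_i^*\in\Sigma(\ell N^3)$.

We need only the $C^0$-bounds in these two statements. Their constants depend on $m$ and on the $\Gamma_r$ with $r\le r(m,n,J)$. We choose $N_*(m)$ larger than these constants. Since $N_{i+1}^{m_{i+1}}\le N^{m+3}$, we obtain (17) for $i+1$.

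*Step 5: Convergence.* By (20), the $C^r$-norm in $(t,x)$ of the $i$th modulation is at most
$$C_r\,a\lambda^r\le C_rN_i^{L(3r+1)-m_i/2}.$$
Since $m_i\to\infty$, these bounds are summable for every $r$. Hence the sums $\sigma_Y$ of the modulations form a bounded family of smooth functions. For $r=J-1$ the bound is at most $CN_i^{-2L}$, so $\|\sigma_Y\|_{C^{J-1}}<\varepsilon$ for large $N_*$.

Finally, (17) gives
$$\|(Y_i-Y_i^*)_{2j}\|_0\le N_i^{6J(L+1)-m_i}\to0,\qquad j\le J.$$
Thus the tuples coincide modulo $\hbar^{2J+1}$ at the time $\lim t_i$. After this time all the metrics are equal to $\hat g$. $\square$

### 4.3. Proofs of the non-uniqueness results

**Proof** (of Theorem 1.2). We may assume that $\hat g\in\mathcal B$. The tuples $Y_g(2T/3)$, $g\in\mathcal B$, form a bounded family and coincide for $|x|\ge3R/2$. We take $Y^*=Y_{\hat g}(2T/3)$.

Let $J_0=\max(5,r+1)$ and $\varepsilon_J=2^{-J}\varepsilon'$, where $\varepsilon'>0$ is small. We apply Proposition 4.2 for $J=J_0,J_0+1,\dots$, with $\varepsilon_J$ in place of $\varepsilon$, on consecutive time intervals starting at $2T/3$.

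Consider first $J=J_0$. If $k$ is large and $\delta$ is small, the numbers $\Gamma_0,\dots,\Gamma_{r_0}$ can be chosen independently of $\mathcal B$. We fix the corresponding $N_0=N_*$, and then decrease $\delta$ so that (16) holds.

Let next $J>J_0$. The previous stage ends with a bounded family of canonical tuples that coincide modulo $\hbar^{2J}$, since they are even. Hence
$$\|Y-Y^*\|_{0,N}\le Ch^{2J}=CN^{-6JL-6J}.$$
Thus (16) holds for all large $N_0$, and no further smallness assumption is needed.

For each $g$, let $\sigma$ be the sum of the functions obtained at all stages. The $J$th term is smooth and has $C^{J-1}$-norm less than $\varepsilon_J$. Hence $\sigma\in C^\infty$ and $\|\sigma\|_{C^r}<\varepsilon'$. We define $g^\sharp=g_\sigma$ in $[2T/3,3T/4]\times B(3R)$, and $g^\sharp=g$ elsewhere. Then (i) holds when $\varepsilon'$ and $\delta$ are small.

For each $J$, the tuples $Y_{g^\sharp}$ coincide modulo $\hbar^{2J+1}$ at the ends of all stages from the $J$th one onwards. By continuity they coincide to all orders at the limit time, and hence at the time $T$. Lemma 2.2 gives (ii). $\square$

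**Proof** (of Corollary 1.3). Sufficiently small perturbations of $\hat g$ in a fixed compact set are globally hyperbolic [1].

Let $D=1+n$. The $l$-jets of metrics at $z_0$ form a manifold of dimension $\frac{D(D+1)}2\binom{D+l}D$. For a fixed metric $g$ on $M$, consider the $l$-jets at $z_0$ of the metrics $c\,\Phi^*g$, where $c>0$ and $\Phi$ is any local diffeomorphism. They are smoothly parametrized by a manifold of dimension $D\binom{D+l+1}D+\binom{D+l}D$. As $D\ge3$, this dimension is smaller for large $l$, and these jets form a null set.

Let $\mathcal B$ be a bounded family as in Theorem 1.2 whose $l$-jets at $z_0$ fill an open set. Given $g_1,\dots,g_i$, we choose $g\in\mathcal B$ whose jet avoids the corresponding null sets, and we put $g_{i+1}=g^\sharp$. $\square$

## 5. Determination of the Minkowski space

In this section we prove Theorem 1.4. We denote $z=(t,x)$, $\Box=\Box_{g_M}$, and $\varphi_\omega^0=t-x\cdot\omega$ for $\omega\in S^{n-1}$.

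### 5.1. The phases, the amplitudes and an integral identity

For small $\delta$, the eikonal equation for $g$ has a smooth solution $\varphi=\varphi_\omega$ in a fixed time slab containing $\overline\Omega$, with $\varphi=\varphi_\omega^0$ at early times. Let $X=\nabla^g\varphi$. Let $a_0,a_1$ solve
$$(2X+\Box_g\varphi)a_0=0,\qquad (2X+\Box_g\varphi)a_1=-\Box_ga_0,\tag{22}$$
with $a_0=1$ and $a_1=0$ at early times.

Consider the wave that initially equals the Heaviside function $(\varphi_\omega^0-s)_+^0$. It has the progressing wave expansion
$$a_0(\varphi-s)_+^0+a_1(\varphi-s)_+ \qquad\text{modulo } C^1.$$
By Definition 1.1, it also equals $(\varphi_\omega^0-s)_+^0$ modulo $C^\infty$ outside $K'$. We compare the jumps of the functions and of their first derivatives, for all $s$. This shows that
$$\psi=\varphi-\varphi_\omega^0,\qquad \alpha=a_0-1,\qquad\text{and}\qquad a_1$$
are supported in $K'$.

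By (22), we have $\operatorname{div}_g(a_0a_1X)=-\frac12a_0\Box_ga_0$. Integration gives
$$\int g^{-1}(d\alpha,d\alpha)\,dV_g=0.\tag{23}$$

Next we fix the coordinates. Choose $\omega_0,\dots,\omega_n$ so that the functions $\varphi_{\omega_i}^0$ are linearly independent. The equations $\varphi_{\omega_i}^0\circ\Phi=\varphi_{\omega_i}$ define a map $\Phi$ that is close to the identity and equal to it outside $K'$. Hence $\Phi$ is a diffeomorphism. We replace $g$ by $\Phi_*g$, which is $O(\delta)$-close to $g_M$ in $C^{k-3}$. Then $\varphi_{\omega_i}=\varphi_{\omega_i}^0$, and we have to show that $g=g_M$.

### 5.2. End of the proof

Let $\epsilon=\|g-g_M\|_{C^l}$, where $l=l(n)$ is large. We write $\mathcal O(\epsilon^j)$ for a function of $(z,\omega)$ that vanishes for $z\notin\Omega$ and has $C^{n+10}$-norm at most $C\epsilon^j$. Integration along the rays shows that $\psi$, $\alpha$ and $a_1$ are $\mathcal O(\epsilon)$.

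**Lemma 5.1.** *We have $\|\alpha\|_{H^1(\mathbb R^{1+n})}\le C\epsilon^{25/24}$, uniformly in $\omega$.*

**Proof.** Bochner's formula and (22) give
$$2X^2\log a_0=\mathrm{Ric}(X,X)+\langle\nabla^2\varphi,\nabla^2\varphi\rangle_g .$$
With $v=-(\partial_t+\omega\cdot\partial_x)$, we obtain from this and the second equation in (22)
$$2v^2\alpha=\mathrm{Ric}(v,v)+\mathcal O(\epsilon^2),\qquad -4v^3a_1=\Box\,\mathrm{Ric}(v,v)+\mathcal O(\epsilon^2).\tag{24}$$

Let $\mathcal F$ be the Fourier transform in $z$, with the dual variable $\zeta=(\zeta_0,\zeta')$, and let $\mathsf q=|\zeta'|^2-\zeta_0^2$. Assume first that $\mathsf q>0$.

On a great circle through $\zeta'/|\zeta'|$, the function $\omega\mapsto\zeta\cdot v$ has two distinct zeros. On this circle $\mathsf q\,\mathcal F\mathrm{Ric}(v,v)$ is a trigonometric polynomial of degree two. By the second formula in (24), at both zeros it agrees, together with its first two derivatives, with a function whose $C^4$-norm is $O(\epsilon^2)$.

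We apply Newton's interpolation formula on the circle with five of these six conditions. The divided differences are bounded by the $C^4$-norm, so the polynomial is $O(\epsilon^2)$, uniformly in the positions of the zeros. The first formula in (24) now gives
$$\mathsf q\,(\zeta\cdot v)^2\,|\mathcal F\alpha|\le C\epsilon^2\qquad\text{when }\mathsf q>0.$$

We also have $|\mathcal F\alpha|\le C\epsilon\langle\zeta\rangle^{-n-10}$ for all $\zeta$. Therefore
$$\int_{\mathsf q>0}\mathsf q\,|\mathcal F\alpha|^2\,d\zeta\le C\epsilon^{1/2}\int|\mathsf q|^{3/4}\,|\zeta\cdot v|^{-1/2}\,|\mathcal F\alpha|^{7/4}\,d\zeta\le C\epsilon^{9/4}.$$

By (23), we have $\int\mathsf q\,|\mathcal F\alpha|^2\,d\zeta=O(\epsilon^3)$. This transfers the above bound to the time-like frequencies, and $\int|\mathsf q|\,|\mathcal F\alpha|^2\,d\zeta\le C\epsilon^{9/4}$. Finally, as $|\mathsf q|^{-1/2}$ is locally integrable, Hölder's inequality gives
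$$\int\langle\zeta\rangle^2|\mathcal F\alpha|^2\le\Big(\int|\mathsf q|\,|\mathcal F\alpha|^2\Big)^{1/3}\Big(\int\langle\zeta\rangle^3|\mathsf q|^{-1/2}|\mathcal F\alpha|^2\Big)^{2/3}\le C\epsilon^{25/12}.\qquad\square$$

**Proof** (of Theorem 1.4). Let $\epsilon_1=\epsilon^{25/24}$. By (22) and Lemma 5.1, we have $\|\Box_g\varphi_\omega\|_{L^2}\le C\epsilon_1$ for all $\omega$. Taking $\omega=\omega_i$, we see that the coordinates satisfy
$$\|\Box_gz^\mu\|_{L^2}\le C\epsilon_1.\tag{25}$$
Hence $\|\Box_g\psi\|_{L^2}\le C\epsilon_1$ for all $\omega$. The energy inequality gives $\|\psi\|_{H^1}\le C\epsilon_1$. By the eikonal equation,
$$\|g^{-1}(d\varphi_\omega^0,d\varphi_\omega^0)\|_{L^2}\le C\epsilon_1.$$

Finitely many light-like directions determine a quadratic form modulo $g_M^{-1}$. Thus
$$|g|^{1/2}g^{-1}=(1+c)\,g_M^{-1}+e,\qquad \|e\|_{L^2}\le C\epsilon_1,$$
where the function $c$ is supported in $\overline\Omega$. Taking the divergence and using (25), we get $\|dc\|_{H^{-1}}\le C\epsilon_1$. As $c$ is supported in a fixed ball, $\|c\|_{L^2}\le C\epsilon_1$.

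Since $n\ge2$, the map $g\mapsto|g|^{1/2}g^{-1}$ is a diffeomorphism near $g_M$. Therefore
$$\|g-g_M\|_{L^2}\le C\epsilon^{25/24}.$$
When $k$ is large enough, interpolation gives
$$\epsilon\le C\,\|g-g_M\|_{L^2}^{0.99}\,\|g-g_M\|_{C^{k-3}}^{0.01}\le C\epsilon^{1.03}.$$
For small $\delta$ this implies that $\epsilon=0$. $\square$
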